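\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}

\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\s}{\sigma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Unknotting in positively curved spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed totally geodesic submanifold of codimension $2$ in a
sphere $(S^n,g)$ of positive sectional curvature is a topologically unknotted
sphere if $n\ge5$, and is smoothly unknotted if moreover $n\ne6$. The same
holds for nonpositive extrinsic curvature if $n\ge13$. For $n=4$ the totally
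geodesic surfaces are topologically unknotted spheres and projective planes,
and both occur. This answers two problems of Fang and Mendon\c ca. We also
prove their Zariski type conjecture for sections of codimension at least $2$,
and disprove it for hypersurface sections.
\end{abstract}

\maketitle

\section{\bf Introduction}

Reznikov \cite{Re} realized every torus knot as a closed geodesic of a
positively curved metric on $S^3$. Fang and Mendon\c ca \cite{FM} asked
whether anything similar happens in higher dimensions.

\vskip 2mm
\noindent {\bf Problem 1}: {\it Can a totally geodesic submanifold of
codimension $2$ in a positively curved sphere $(S^n,g)$ be knotted when
$n>3$?}
\vskip 2mm

Fixed point sets of isometries are totally geodesic. For smooth actions the
Smith conjecture fails in high dimensions (cf. \cite{Go}), and their second
problem asks whether positive curvature restores it.

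\vskip 2mm
\noindent {\bf Problem 2}: {\it Suppose that the fixed point set of an
isometric $\Z_p$-action on a positively curved $(S^n,g)$, $n\ge5$, has
codimension $2$. Must it be unknotted?}
\vskip 2mm

The best earlier result known to us is \cite[Theorem 1.2]{FM}. It says that
a closed submanifold $K\subset(S^n,g)$ of codimension $2$ is homeomorphic to
$S^{n-2}$ and has $\pi_1(S^n-K)\cong\Z$, if $K$ is totally geodesic and
$n\ge5$, or if $K$ has nonpositive extrinsic curvature\footnote{That is, the
sectional curvature of each plane tangent to $K$ is no larger in $K$ than in
the ambient manifold.} and $n\ge14$. This leaves both problems open, since
nontrivial knots with group $\Z$ exist for every $n\ge5$. For the fixed
point set of a circle action, unknottedness follows from the work of Grove
and Searle \cite{GS}.

The connectedness theorems of Wilking \cite{Wi} and of Fang, Mendon\c ca and
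Rong \cite{FMR} compare a submanifold with the ambient manifold, and this
comparison does not see knotting. What is missing is a theorem about
complements. One such statement, modeled on Zariski's theorem in algebraic
geometry, was proposed in \cite{FM}.

\begin{conjecture}[Fang--Mendon\c ca]
Let $N^n$ and $H$ be transverse closed totally geodesic submanifolds of a
positively curved manifold $M^m$. Then the pair $(M-H,N-H)$ is
$(2n-m+1)$-connected.
\end{conjecture}

Here $(A,B)$ is {\it $\ell$-connected} if every map
$(D^i,S^{i-1})\to(A,B)$ with $0\le i\le\ell$ is homotopic rel $S^{i-1}$ to a
map into $B$. Equivalently, $\pi_i(B)\to\pi_i(A)$ is bijective for $i<\ell$
and onto for $i=\ell$. Surjectivity on $\pi_1$ was proved in
\cite[Theorem 1.4]{FM}.

Throughout, $M$ is closed and connected. Submanifolds are smooth, closed,
embedded and nonempty, but need not be connected. We call $K\subset S^n$
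{\it topologically unknotted} if $(S^n,K)$ is homeomorphic to the standard
pair $(S^n,S^{n-2})$, and {\it smoothly unknotted} if $K$ bounds a smoothly
embedded disc. Our main result is the following.

\begin{theorem}
Let $g$ be a metric of positive sectional curvature on $S^n$, and let
$K\subset S^n$ be a submanifold of codimension $2$ with nonpositive extrinsic
curvature. Then $K$ is topologically unknotted in each of the following
cases:

(1.2.1) $n\ge13$;

(1.2.2) $n\ge5$ and $K$ is totally geodesic;

(1.2.3) $K$ is a homotopy sphere, and either $n=12$, or $n=4$ and $K$ is
totally geodesic.

\noindent In these cases $K$ is smoothly unknotted if $n\ne4,6$. For $n=6$
it is smoothly unknotted if and only if it is diffeomorphic to $S^4$.
\end{theorem}

Thus Reznikov's examples live in the only dimension in which a totally
geodesic sphere of codimension $2$ can be topologically knotted. Problem 2
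has a positive answer as well.

\begin{corollary}
Let $\Z_p$, $p\ge2$, act effectively and isometrically on a positively curved
$(S^n,g)$, $n\ge4$. If the fixed point set has a component of codimension
$2$, then it is a topologically unknotted sphere, and the action is
topologically conjugate to a linear action.
\end{corollary}

The bound in (1.2.2) is sharp, by the next theorem. Its last assertion
confirms a suggestion of Reznikov \cite[3.6]{Re}, who proposed smoothing the
quotient of $\CP^2$ by conjugation and left the positivity of the curvature
as a problem.

\begin{theorem}
Let $K$ be a totally geodesic surface in a positively curved $(S^4,g)$. Then
$(S^4,K)$ is homeomorphic to $(S^4,S^2)$ or to $(S^4,\RP^2)$, with the
standard embeddings. Both cases occur.
\end{theorem}

These results come from two connectedness theorems for complements. Recall
that $M$ has {\it positive $k$-Ricci curvature} if
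$\sum_{j=1}^k\sec(v,e_j)>0$ for all orthonormal $v,e_1,\dots,e_k$; for $k=1$
this means positive sectional curvature. For a submanifold $H$ with second
fundamental form $\alpha_H$, let $s(H)$ be the largest number of positive
eigenvalues of $\langle\alpha_H(\cdot,\cdot),\xi\rangle$, as $\xi$ runs over
all normal vectors (compare the saddle submanifolds of \cite{BR}). Then
$s(H)=0$ exactly when $H$ is totally geodesic. Nonpositive extrinsic
curvature implies $s(H)\le\operatorname{codim}H$, see Lemma 3.4.

\begin{theorem}
Let $M^m$ have positive $k$-Ricci curvature, let $H$ be a submanifold of
codimension $c\ge2$, and let $V$ be the open $\e$-tubular neighborhood of $H$
for small $\e>0$. Then $(M-V,\p V)$ is $(m-2c-2s(H)-k+2)$-connected.
\end{theorem}

For a totally geodesic $H$ of codimension $2$ in positive sectional
curvature, the pair is thus $(m-3)$-connected. Lemma 2.2 of \cite{FM} gives
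$1$-connectedness.

\begin{theorem}
Let $M^m$ have positive $k$-Ricci curvature, and let $N^n$ and $H$ be
transverse submanifolds of positive codimension. Then $(M-H,N-H)$ is
$\ell$-connected, where
$$\ell=\min\{\,2n-m-2s(N)-k+2,\ \ n-s(N)-s(H)-k\,\}.$$
In particular, Conjecture 1.1 holds if $n\le m-2$. If $n=m-1$ it holds with a
loss of one degree, and for every $m\ge3$ there are examples in which this
loss occurs.
\end{theorem}

We use Morse theory on spaces of paths, as in \cite{Wi} and \cite{FMR}, with
Frankel's second variation argument \cite{Fr}. The proof in \cite{FM}
minimizes length among paths lying in $M-V$. Higher critical points of that
problem may run along $\p V$, and their index is hard to control. We let the
paths cross $H$ and keep only their end point away from it. All critical
paths are then geodesics of $M$, and the relevant ones cross $H$ just before
they end, which raises their index by $c-1$. This use of an omitted stratum
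is in the spirit of the Zariski--Lefschetz theorems of Goresky and MacPherson
\cite{GM}.

\vskip 2mm
\noindent {\bf Remark 1.7}: We prove the conclusions of Theorem 1.2 for any
homotopy $n$-sphere with positive $k$-Ricci curvature and any submanifold $K$
of codimension $2$ with $s(K)\le s$, under either of the conditions

(1.7.1) $n\ge4s+2k+3$;

(1.7.2) $n=4s+2k+2$ and $K$ is a homotopy sphere.

\vskip 2mm
\noindent {\bf Remark 1.8}: Two points are not settled here. We do not know
whether smooth unknotting always holds for $n=4,6$. Nor do we know whether
$13$ is the best bound in (1.2.1). The flat torus $T^3$ in the round $S^5$
shows that the best bound is at least $6$.

\section{\bf Two lemmas on geodesics crossing a submanifold}

No curvature assumption is made in this section. Let $N,H\subset M$ be
submanifolds, let $c\ge1$ be the codimension of $H$, and let $\rho$ be the
distance from $H$. Fix $\e_0>0$ below the normal injectivity radius of $H$.
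For $0<r<\e_0$ the tube $T_r=\rho^{-1}(r)$ is a smooth hypersurface.

A {\it chord} from $N$ to $H$ is a nonconstant geodesic which starts on $N$
and ends on $H$, orthogonally at both ends. It may meet $N$ and $H$ in
between. Let $\s:[0,a]\to M$ be a chord of unit speed. A piecewise smooth
field $Y\perp\s'$ is {\it admissible} if $Y(0)\in TN$ and $Y(a)\in TH$. On
such fields the index form is
\begin{align*}
I_\s(Y,U)={}&\int_0^a\big(\langle Y',U'\rangle-\langle R(Y,\s')\s',U\rangle\big)\,dt\\
&-\langle\alpha_N(Y,U),\s'(0)\rangle+\langle\alpha_H(Y,U),\s'(a)\rangle .
\end{align*}
We write $\ind\s$ for its index.

\begin{lemma}
Let $\s:[0,a]\to M$ be a unit speed chord from $N$ to $H$, and let
$\g:[0,a+r]\to M$ be its extension as a geodesic, $0<r<\e_0$. Then $\g$ is a
chord from $N$ to $T_r$, and
$$\ind\g\ge\ind\s+c-1.$$
\end{lemma}

\begin{proof}
The first assertion is the Gauss lemma. Let $\mathcal J$ be the space of
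Jacobi fields on $[a,a+r]$ that come from variations through unit speed
geodesics leaving $H$ orthogonally at time $a$. These fields are normal to
$\g$. The map $J\mapsto J(a)$ sends $\mathcal J$ onto $T_{\g(a)}H$, with
kernel of dimension $c-1$. The geodesics of such a variation meet both $H$
and $T_r$ orthogonally. Hence $J(a+r)$ is tangent to $T_r$, and
\begin{align*}
\langle J'(a),v\rangle&=-\langle\alpha_H(J,v),\g'\rangle &&\text{for } v\in T_{\g(a)}H,\\
\langle J'(a+r),v\rangle&=-\langle\alpha_{T_r}(J,v),\g'\rangle &&\text{for } v\in T_{\g(a+r)}T_r.
\end{align*}

Choose a space $W_0$ of dimension $\ind\s$ on which $I_\s$ is negative
definite. Let $W$ consist of the continuous fields $Y$ along $\g$ with
$Y_0:=Y|_{[0,a]}\in W_0$ and $J:=Y|_{[a,a+r]}\in\mathcal J$. They are
admissible for $\g$, and $\dim W=\ind\s+c-1$. If $Y\in W$ and $U$ is
admissible for $\g$, integration by parts on $[a,a+r]$ gives
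\begin{align*}
I_\g(Y,U)={}&\int_0^a\big(\langle Y',U'\rangle-\langle R(Y,\g')\g',U\rangle\big)\,dt\\
&-\langle\alpha_N(Y,U),\g'(0)\rangle-\langle J'(a),U(a)\rangle .
\end{align*}
In particular $I_\g(Y,Y)=I_\s(Y_0,Y_0)\le0$, with equality only if $Y_0=0$.
If $Y_0=0$ and $Y\ne0$, then $J'(a)\ne0$. In this case any admissible $U$
with $U(a)=J'(a)$ satisfies $I_\g(Y,U)\ne0$.

We can therefore enlarge $W$ to a finite-dimensional space $W'$ of admissible
fields such that $W$ meets the null space $E_0$ of $I_\g|_{W'}$ trivially.
Diagonalize the form and write $W'=E_-\oplus E_0\oplus E_+$. Since $I_\g\le0$
on $W$, we have $W\cap(E_0\oplus E_+)=W\cap E_0=0$. Thus
$\dim E_-\ge\dim W$.
\end{proof}

We recall the finite-dimensional model of the path space
\cite[\S\S15--16]{Mi1}. Let $b>0$, and let $q>b/\operatorname{inj}(M)^2$ be
an integer. For $x=(x_0,\dots,x_q)\in M^{q+1}$ put
$$E(x)=q\sum_{j=1}^qd(x_{j-1},x_j)^2 .$$
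On $\{E<b\}$ the function $E$ is smooth, and we identify $x$ with the broken
geodesic $\g:[0,1]\to M$ through the points $\g(j/q)=x_j$. Its energy is
$E(x)$, so its length is at most $\sqrt{E(x)}$. If $x_0$ and $x_q$ are
confined to two submanifolds, the nonconstant critical points of $E$ are
chords between them. The index of such a critical point is at least that of
the chord, because replacing a field by the broken Jacobi field with the same
values at the $x_j$ does not increase the index form.

Every compact continuous family of paths can be moved into such a model with
its end points fixed. Replace the paths by broken geodesics with breaks at
$j/q_0$, for $q_0$ large. Then choose any $b$ above all their energies, and
take for $q$ a large multiple of $q_0$. Minimal geodesics of constant speed
are left unchanged.

We also use the following standard fact.

\vskip 2mm
\noindent $(*)$ {\it Let $F:\mathcal B\to[0,b)$ be a proper smooth function
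on a manifold, and let $0<2\delta<b$. Suppose that every critical point with
$F\ge\delta$ has index greater than $i$. Then every map $D^i\to\mathcal B$
sending $S^{i-1}$ into $\{F\le\delta\}$ is homotopic rel $S^{i-1}$ to a map
into $\{F<2\delta\}$.}
\vskip 2mm

\noindent The critical points may be degenerate. To prove $(*)$, take $b'<b$
above $2\delta$ and above the values of $F$ on the disc. Approximate $F$ by a
Morse function, uniformly on $\mathcal B$ and in $C^2$ on
$\{\delta\le F\le b'\}$. Its critical points in this compact set still have
index greater than $i$ \cite[Lemma 22.4]{Mi1}. So only cells of dimension
greater than $i$ are attached between a regular level near $3\delta/2$ and
one just below $b'$.

\begin{lemma}
Suppose that $(M,N)$ is $i$-connected and that every chord from $N$ to $H$
has index at least $i-c+2$.

(2.2.1) If $N=H$ and $V=\{\rho<\e\}$ with $2\e<\e_0$, then every map
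$f:(D^i,S^{i-1})\to(M-V,\p V)$ is homotopic rel $S^{i-1}$ to a map into
$\p V$.

(2.2.2) If $N$ is transverse to $H$, then every map
$f:(D^i,S^{i-1})\to(M-H,N-H)$ is homotopic rel $S^{i-1}$ to a map into $N-H$.
\end{lemma}

\begin{proof}
In the second case choose $\e<\e_0$ so small that $\rho\circ f\ge\e$ and no
unit speed geodesic normal to $H$ meets $N$ orthogonally at a time in
$[0,\e]$. If this were impossible, a limit would give a unit vector at a
point of $N\cap H$ normal to both, contradicting transversality.

Choose a smooth convex function $\phi:(0,\infty)\to[0,\infty)$ with $\phi=0$
on $[\e,\infty)$, $\phi'<0$ on $(0,\e)$, and $\phi(r)\to\infty$ as $r\to0$.
Put $\delta=2\e^2$ in the first case. In the second case take $\delta>0$ with
$2\delta<\min\{\phi(\e/2),\e^2/4\}$.

We first lift $f$ to a family of paths starting on $N$. For $z\in D^i$ let
$\Gamma(z,1)=f(z)$. For $z\in S^{i-1}$ let $\Gamma(z,\cdot)$ be the radial
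segment from $H$ to $f(z)$ in the first case, and the constant path in the
second. This defines $\Gamma$ on the $i$-disc
$D^i\times\{1\}\cup S^{i-1}\times[0,1]$, and the boundary of this disc is
mapped into $N$. Since $(M,N)$ is $i$-connected, $\Gamma$ extends to
$D^i\times[0,1]$ with $\Gamma(D^i\times\{0\})\subset N$.

Move this family into a finite-dimensional model with $b>2\delta$, and set
$$F(x)=E(x)+\phi(\rho(x_q)),\qquad
\mathcal B=\{x\in N\times M^{q-1}\times(M-H):F(x)<b\}.$$
The function $F:\mathcal B\to[0,b)$ is smooth and proper. We have obtained a
map $\hat f:D^i\to\mathcal B$ whose last coordinate is $f$. On $S^{i-1}$ the
value of $F\circ\hat f$ is $\e^2$ in the first case and $0$ in the second, so
it is less than $\delta$.

Let $\g$ be a critical point of $F$, of length $L$, and put $r=\rho(\g(1))$.
By the first variation formula, $\g$ is an unbroken geodesic with
$$\g'(0)\perp N,\qquad 2\g'(1)=-\nabla(\phi\circ\rho).$$
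If $r\ge\e$, then $\g$ is constant and $F(\g)=0$. If $r<\e$, then
$2L=-\phi'(r)>0$, and $\g$ arrives at its end point moving radially away from
$H$. There are then two possibilities.

Suppose that $L\le r$, so that $\g$ is part of a radial segment. In the
second case the choice of $\e$ excludes this. In the first case
$\g(0)\in H$ forces $L=r$. Then $r$ is a critical point, hence the minimum
point, of the convex function $t^2+\phi(t)$. So $F(\g)\le\e^2<\delta$.

Suppose that $L>r$. Then $\g$ crosses $H$ orthogonally at length $L-r$, so it
is the extension by $r$ of a chord from $N$ to $H$. On the hypersurface
$\{x_q\in T_r\}$ of $\mathcal B$, the functions $F$ and $E$ differ by a
constant. By Lemma 2.1, the index of $F$ at $\g$ is at least
$(i-c+2)+(c-1)=i+1$.

Thus $(*)$ applies, and $\hat f$ is homotopic rel $S^{i-1}$ to a map
$\hat f_1$ into $\{F<2\delta\}$. Taking last coordinates, we get a homotopy
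rel $S^{i-1}$ in $M-H$ from $f$ to a map $f_1$.

In the first case the paths $\hat f_1(z)$ start on $H$ and have length less
than $2\e$, so $\rho\circ f_1<2\e$. Compose the homotopy with the radial
retraction $M-H\to M-V$, and then deform $\{\e\le\rho<2\e\}$ radially onto
$\p V$. This proves (2.2.1).

In the second case the paths $\hat f_1(z)$ have length less than $\e/2$ and
end in $\{\rho>\e/2\}$, so they miss $H$. They are constant for
$z\in S^{i-1}$. Sliding each end point back along its path deforms $f_1$ rel
$S^{i-1}$ into $N-H$. This proves (2.2.2).
\end{proof}

\section{\bf Proofs of the main theorems}

We begin with four known results. For submanifolds $N,H$ of a manifold $M^m$
with positive $k$-Ricci curvature, put $\mu_N=\dim N-s(N)$ and
$$\ell(N,H)=\mu_N+\mu_H-m-k+2 .$$
The first result is due to Wilking \cite{Wi} in the totally geodesic case. It
appears in \cite{FMR} with the asymptotic index $\nu_N\le\mu_N$ in place of
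$\mu_N$ (see also \cite{BR}, \cite{GW}). We repeat their argument in the form
we need.

\begin{theorem}
Every chord from $N$ to $H$ has index at least $\ell(N,H)$, and $(M,N)$ is
$\ell(N,N)$-connected.
\end{theorem}

\begin{proof}
Let $\s$ be a chord. The two boundary terms of $I_\s$ are nonpositive on
subspaces of $T_{\s(0)}N$ and $T_{\s(a)}H$ of dimensions $\mu_N$ and $\mu_H$.
Both subspaces are orthogonal to $\s'$. So the parallel fields with end
values in them form a space of dimension at least $\mu_N+\mu_H-(m-1)$. On
this space $I_\s(Y,Y)\le-\int\langle R(Y,\s')\s',Y\rangle$. The form on the
right has negative trace on every $k$-dimensional subspace, so it has at most
$k-1$ nonnegative eigenvalues. This gives the index bound.

Let $1\le i\le\ell(N,N)$. Regard a map $(D^i,S^{i-1})\to(M,N)$ as a family of
paths with both ends on $N$, parametrized by $D^{i-1}$ and constant over
$S^{i-2}$. Apply $(*)$ to $E$ with $\delta$ small. It deforms the family into
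paths lying in a tubular neighborhood of $N$, which retracts to $N$.
\end{proof}

\begin{theorem}[Milnor \cite{Mi2}]
Let $X$ be a compact orientable $n$-manifold with the integral homology of a
circle, and let $\tilde X$ be its infinite cyclic cover. For every field
$\mathbb F$, the space $H_j(\tilde X;\mathbb F)$ is finite-dimensional and
dual to $H_{n-1-j}(\tilde X,\p\tilde X;\mathbb F)$.
\end{theorem}

\begin{theorem}
Let $M$ be a closed topological manifold homotopy equivalent to $S^n$,
$n\ge4$. Let $K\subset M$ be a locally flat $(n-2)$-sphere such that $M-K$ is
homotopy equivalent to $S^1$.

(3.3.1) The pair $(M,K)$ is homeomorphic to $(S^n,S^{n-2})$.

(3.3.2) If the pair is smooth, then $K$ bounds a smooth disc, provided that
$n=5$, or $n\ge7$, or $n=6$ and $K$ is diffeomorphic to $S^4$.
\end{theorem}

Given the topological Poincar\'e conjecture, (3.3.1) is due to Stallings
\cite{St} for $n\ge5$, and is \cite[Theorem 11.7A]{FQ} for $n=4$. Part
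(3.3.2) is Levine's unknotting theorem \cite{Lv1}. For $n=5$ both spheres are
standard; see \cite{Sh}, \cite{Lv2}. For $n\ge6$, exotic smooth structures
cause no trouble. By \cite{BL} the exterior of $K$ fibers over $S^1$, with a
contractible fiber bounded by a parallel copy of $K$. This fiber is a disc by
\cite[\S9]{Mi3}.

\begin{lemma}[Otsuki, cf. \cite{Fl}]
If $H$ has codimension $c$ and nonpositive extrinsic curvature, then
$s(H)\le c$.
\end{lemma}

\begin{proof}
Suppose that $\langle\alpha_H,\xi\rangle$ is positive definite on a subspace
$W$ of dimension $c+1$. The $c$ complex quadratic equations $\alpha_H(z,z)=0$
have a nonzero solution $z=x+\sqrt{-1}\,y$ in $W\otimes\mathbb C$. Then
$\alpha_H(x,x)=\alpha_H(y,y)\ne0$ and $\alpha_H(x,y)=0$. By the Gauss
equation, $x$ and $y$ span a plane of positive extrinsic curvature.
\end{proof}

\begin{proof}[Proof of Theorem 1.5]
The asserted connectivity is $\ell(H,H)$. Let $i\le\ell(H,H)$. By Theorem
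3.1, $(M,H)$ is $i$-connected, and all chords from $H$ to $H$ have index at
least $i\ge i-c+2$. Now apply (2.2.1).
\end{proof}

\begin{proof}[Proof of Theorem 1.6]
Let $c$ be the codimension of $H$. The two numbers in the minimum are
$\ell(N,N)$ and $\ell(N,H)+c-2$. So Theorem 3.1 allows us to apply (2.2.2)
for every $i\le\ell$. If $k=1$ and $N,H$ are totally geodesic, then
$\ell=\min\{2n-m+1,n-1\}$. This equals $2n-m+1$ for $n\le m-2$, and $2n-m$
for $n=m-1$. The examples are given in 4.1.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
Let $M$ be a homotopy $n$-sphere and assume (1.7.1) or (1.7.2). By Lemma 3.4,
the theorem is the case $k=1$ with $s=2$ or $s=0$. Put
$\ell=n-2-2s-k\le\ell(K,K)$. Then
$$1\le\ell\le n-3,\qquad 2\ell\ge n-2 .$$

Under (1.7.1) we even have $2\ell\ge n-1$ and $\ell\ge2$. By Theorem 3.1, $K$
is $(\ell-1)$-connected, and $\ell-1\ge\lfloor(n-2)/2\rfloor$. Poincar\'e
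duality shows that $K$ is a homotopy sphere. So in both cases $K$ is
homeomorphic to $S^{n-2}$, by the theorems of Smale, Freedman and Perelman.

The normal bundle of $K$ is trivial, because it is orientable and its Euler
class comes from $H^2(M)=0$. Thus $X=M-V$ has boundary $K\times S^1$. By
Alexander duality, $X$ has the homology of a circle. By Theorem 1.5,
$(X,\p X)$ is $\ell$-connected. In particular $\pi_1(\p X)\cong\Z$ maps onto
$\pi_1(X)$, and this map is an isomorphism since $H_1(X)\cong\Z$.

The infinite cyclic cover $\tilde X$ is therefore simply connected, its
boundary is $K\times\mathbb R$, and $(\tilde X,\p\tilde X)$ is
$\ell$-connected. Take coefficients in any field. We have
$H_j(\tilde X,\p\tilde X)=0$ for $j\le\ell$. Since $\ell\le n-3$, the exact
sequence of the pair gives $H_j(\tilde X)=0$ for $0<j\le\ell$. Theorem 3.2
gives $H_j(\tilde X)=0$ for $j\ge n-1-\ell$. As $n-1-\ell\le\ell+1$, these
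two ranges cover all $j>0$.

Hence $\tilde X$ is acyclic over every field, and so over $\Z$. It is then
contractible, and $M-K$ is homotopy equivalent to $S^1$. Theorem 3.3
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 1.4]
Here $\ell(K,K)=1$, so $K$ is connected by Theorem 3.1. Having positive
curvature, it is $S^2$ or $\RP^2$. The first case is covered by (1.2.3).

Let $K=\RP^2$ and $X=S^4-V$. A meridian, being a fiber of the circle bundle
$\p X\to K$, generates a normal subgroup of $\pi_1(\p X)$. By Theorem 1.5,
$\pi_1(\p X)\to\pi_1(X)$ is onto, so the meridian also generates a normal
subgroup of $\pi_1(X)$. The quotient by this subgroup is $\pi_1(S^4)=0$. Thus
$\pi_1(X)$ is cyclic, and $\pi_1(X)\cong H_1(X)\cong\Z_2$. By a theorem of
Lawson \cite{La}, a smooth projective plane in $S^4$ with this group is
topologically standard. An example is constructed in 4.2.
\end{proof}

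\begin{proof}[Proof of Corollary 1.3]
Let $K$ be a component of codimension $2$. The group acts faithfully on each
normal plane of $K$ and fixes no nonzero vector there, so it acts by
rotations. Hence $K$ is a component of the fixed point set of each subgroup
of prime order. By Smith theory \cite[Ch.~III]{Br}, that set is a homology
sphere modulo the prime, so it equals $K$. The action is therefore free on
$S^n-K$, and $K\ne\RP^2$. By Theorems 1.2 and 1.4, $K$ is a topologically
unknotted sphere.

The quotient $Q=S^n/\Z_p$ is a topological manifold
$(K\times D^2)\cup X'$, where $X'=X/\Z_p$ and $X=S^n-V$. The pair
$(X',\p X')$ is $1$-connected, because its cover $(X,\p X)$ is. So
$\pi_1(X')$ is generated by a meridian. Since $X'$ is covered by
$X\simeq S^1$, it follows that $X'\simeq S^1$, and that the inclusion of
$\p X'=K\times S^1$ corresponds to the projection to $S^1$. Thus $Q$ is
homotopy equivalent to the join $K*S^1\cong S^n$.

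By (3.3.1), $(Q,K)$ is homeomorphic to the standard pair, which is also the
quotient of $(S^n,S^{n-2})$ by a linear rotation of order $p$. This
homeomorphism lifts to the unique connected $p$-fold covers of the
complements. The lift extends continuously over $K$, since each point of $K$
has a single preimage, and it conjugates the two groups of deck
transformations.
\end{proof}

\section{\bf Two examples}

\subsection{Hypersurface sections}
Let $N$ be an equator of the round $S^m$, $m\ge3$. Let $H$ be the union of
two disjoint great circles, neither contained in $N$. They meet $N$
transversely in four points, so
$$H_{m-2}(N-H)\cong\Z^3,\qquad H_{m-2}(S^m-H)\cong\Z^2 .$$
The pair $(S^m-H,N-H)$ is therefore not $(m-1)$-connected, contrary to
Conjecture 1.1.

One can also make $H$ connected. On $S^m=S^1*S^{m-2}$ take the metric
$$dr^2+w(r)^2d\theta^2+v(r)^2g_{S^{m-2}},\qquad 0\le r\le3,$$
with $v'',w''<0$ on $(0,3)$, where $(w,v)=(2\cos r,\sin r)$ near $0$ and
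$(w,v)=(\sin(3-r),\cos(3-r))$ near $3$. It has positive curvature. Near $r=0$
the map $(r,\theta,y)\mapsto(e^{2\sqrt{-1}\theta}\cos r,\,y\sin r)$ is a
Riemannian double covering of a neighborhood of a great circle in the round
sphere. Let $N$ be the fixed point set of the reflection $y_1\mapsto-y_1$.
Let $H$ be the preimage of a nearby great circle transverse to $\{y_1=0\}$.
Then $H$ is a simple closed geodesic meeting $N$ transversely in four points,
and the two groups above are $\Z^3$ and $\Z$.

\subsection{A totally geodesic projective plane in $S^4$}
Give $\CP^2$ the Fubini--Study metric $g_{FS}$ with $1\le\sec\le4$, and let
$\tau$ be complex conjugation. Its fixed point set $P=\RP^2$ is totally
geodesic of curvature $1$, and $\CP^2/\tau$ is diffeomorphic to $S^4$
\cite{Ku}. The quotient metric has cone angle $\pi$ along $P$. As proposed in
\cite{Re}, we open this angle (see \cite{Sp} for related smoothings). We do
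so after making the metric rotationally symmetric near $P$.

Let $t$ be the distance from $P$, and let $\theta$ be the angular form of the
normal connection, defined up to sign. The complex structure identifies the
normal bundle with $TP$, so $d\theta$ is the area form of $P$ up to sign.
Near $P$ consider the $\tau$-invariant metrics
$$g_f=dt^2+f(t)^2\theta^2+h(t)^2g_P,\qquad h(t)=\cos3t,$$
where $f$ is smooth and odd. If $f'(0)=1$, then $g_f$ is smooth on $\CP^2$
near $P$. If $f'(0)=2$, it descends to a smooth metric on $\CP^2/\tau$ near
$P$. In both cases $P$ is totally geodesic, since $h'(0)=0$.

Take an orthonormal frame with $e_0=\p_t$, $e_1$ tangent to the normal
circles, and $e_2,e_3$ horizontal. The structure equations give the sectional
curvatures
\begin{gather*}
K_{01}=-\frac{f''}{f},\qquad K_{02}=K_{03}=9,\\
K_{12}=K_{13}=-\frac{f'h'}{fh}+\frac{f^2}{4h^4},\qquad
K_{23}=\frac{1-h'^2}{h^2}-\frac{3f^2}{4h^4}.
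\end{gather*}
Up to symmetries, the only other nonzero components are
$$R_{0123}=-2R_{0231}=-2R_{0312}=\pm\kappa,\qquad \kappa=\frac{f'h-fh'}{h^3}.$$
Write a unit decomposable bivector as
$\sum(x_i\,e_0\wedge e_i+y_i\,e_j\wedge e_l)$, with $(i,j,l)$ running over
the cyclic permutations of $(1,2,3)$. Using the Pl\"ucker relation
$\sum x_iy_i=0$, we find that its curvature is
$$\sum\big(K_{0i}x_i^2+K_{jl}y_i^2\big)\pm3\kappa(x_2y_2+x_3y_3).$$
This is positive if all the $K_{ij}$ are positive and
$9\kappa^2<4K_{02}K_{12}$. Suppose that on an interval $[0,t']$ we have
\begin{equation}
\tfrac12\le f'\le2,\qquad -f''/f>0\ \text{ (including the limit at $0$)}.
\tag{4.2.1}
\end{equation}
Then $0\le f\le2t$, so $K_{12}\ge9/4$, $K_{23}=1+O(t^2)$ and
$|\kappa|\le2+O(t^2)$, uniformly in $f$. Since $36<81$, there is a $t_0>0$,
independent of $f$, such that (4.2.1) with $t'\le t_0$ makes $g_f$ positively
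curved on $\{t\le t'\}$.

First take $f_0=\sin t$. As $P$ is totally geodesic, $g_{f_0}$ and $g_{FS}$
both differ from $dt^2+t^2\theta^2+g_P$ by $O(t^2)$, so they agree to first
order along $P$. For $\eta>0$ take a logarithmic cutoff
$\chi:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,\eta]$,
with $|t\chi'|,|t^2\chi''|\le\eta$. The curvature tensor of
$g_1=(1-\chi)g_{FS}+\chi g_{f_0}$ differs by $O(\eta)$ from the same convex
combination of the two curvature tensors. For small $\eta$, therefore, $g_1$
is a $\tau$-invariant metric of positive curvature on $\CP^2$. It equals
$g_{f_0}$ on $\{t\le t_1\}$ for some $0<t_1\le\min\{t_0,1\}$.

Now fix a smooth $\psi$ equal to $1$ on $[0,t_1/2]$ and to $0$ near $t_1$. On
$\{t\le t_1\}$ replace $f_0$ by
$$f=\sin t+\psi(t)\,\lambda\tanh(t/\lambda),\qquad\lambda>0 .$$
Then $f'(0)=2$, and (4.2.1) holds on $[0,t_1/2]$. On $[t_1/2,t_1]$ we have
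$f\to f_0$ in $C^2$ as $\lambda\to0$. For small $\lambda$ we thus obtain a
smooth metric of positive sectional curvature on $\CP^2/\tau\cong S^4$ in
which $\RP^2$ is totally geodesic. This completes the proof of Theorem 1.4.

\end{document}
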